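\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prob}{Problem}[section]
\newtheorem*{mthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Slater determinants with transmuted statistics]
{Absence of Bose condensation for Slater determinants with transmuted
statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\varphi_1,\dots,\varphi_N$, $N\geq 2$, be orthonormal functions in
$L^2(\R^d)$ and $\Phi=(N!)^{-1/2}\det(\varphi_i(x_j))$ their Slater
determinant. By a \emph{phase} we mean a Borel function $u$ of modulus one
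on $\R^d\times\R^d$. To $\Phi$ and $u$ we attach the wave function
$$
\Psi(x_1,\dots,x_N)=\Phi(x_1,\dots,x_N)\prod_{i<j}u(x_i,x_j)
$$
and its one-body density matrix
$$
\gamma(x,y)=N\int\Psi(x,\mathbf z)\overline{\Psi(y,\mathbf z)}\,d\mathbf z,
\qquad \mathbf z=(z_2,\dots,z_N).
$$
This is a positive operator of trace $N$, and we write $\lambda(\Phi,u)$
for its largest eigenvalue. For free fermions, $\lambda(\Phi,1)=1$.

We call $u$ \emph{odd} if $u(y,x)=-u(x,y)$ for $x\neq y$. In that case
$\Psi$ is symmetric and describes bosons, which are condensed in the sense
of Penrose and Onsager \cite{PO} when $\lambda(\Phi,u)$ is of order $N$.
Girardeau's mapping \cite{G1} and the Jordan--Wigner transformations in one
and two dimensions \cite{F} are given by odd phases. So is the flux
attachment $u(x,y)=(|x-y|/(x-y))^m$ on $\mathbb C$, with $m$ odd, which
turns electrons into the composite bosons of the quantum Hall effect
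\cite{GM,ZHK}.

\begin{prob}[Condensation by a change of statistics]
Can an odd phase turn a Slater determinant into a Bose condensate, or is
$\lambda(\Phi,u)=o(N)$ uniformly in $\Phi$ and $u$?
\end{prob}

On the line there is a continuous family of statistics. For $0<a<1$ let
$u_a(x,y)=1$ if $x\leq y$ and $u_a(x,y)=e^{-2\pi ia}$ if $x>y$. Then $\Psi$
is a state of impenetrable anyons \cite{G2}, and $a=1/2$ gives bosons.

\begin{prob}[Universality of the exponent]
Is $\lambda(\Phi,u_a)\leq N^{2a(1-a)+o(1)}$ uniformly in $\Phi$, and hence
in every trap, in every excited state and at every time?
\end{prob}

Both questions have been studied for particular orbitals; the uniform
formulations above are ours. For the bosonic ground state on a circle,
Lenard \cite{L} obtained the bound $O(\sqrt N)$, and Claeys and Krasovsky
\cite{CK} established the exact asymptotics. The exponent $2a(1-a)$ is the
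one found for the anyonic ground state on a circle by Santachiara and
Calabrese \cite{SC}, and for the harmonic trap, by a replica calculation, by
Marmorini, Pepe and Calabrese \cite{MPC}. Rigol and Muramatsu \cite{RM1,RM2}
observed the $\sqrt N$ law numerically for trapped lattice bosons, in and
out of equilibrium. In the plane, composite bosons condense in the mean
field theory of Zhang, Hansson and Kivelson \cite{ZHK}. For the filled
lowest Landau level, however, Girvin and MacDonald \cite{GM} found that
$\gamma$ decays like $|x-y|^{-1/2}$, which corresponds to $\lambda$ of
order $N^{3/4}$.

We solve both problems, with no hypothesis on the orbitals. Condensation is
impossible for every odd phase in every dimension. For flux attachment the
condensate fraction is bounded by a negative power of $N$. On the line the
exponent $2a(1-a)$ is a universal upper bound.

\section{Statements of the main results}

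We fix Borel representatives of the orbitals and regard
$v(x)=(\varphi_i(x))_i$ as a column vector. Let $K(x,y)=v(y)^*v(x)$ and
$d\rho=|v(x)|^2dx$. The measure $\rho$ has no atoms, and
$\rho(\R^d)=\iint|K|^2=N$. The word \emph{mass} refers to $\rho$.
For a bounded function $w$ let
$$
M(w)=\int w(x)v(x)v(x)^*dx,
$$
so that $M(1)$ is the identity matrix. Andr\'eief's identity gives
\begin{equation}\label{det}
\int|\Phi|^2\prod_{j=1}^Nw(x_j)\,dx_1\cdots dx_N=\det M(w).
\end{equation}
If we expand both determinants in $\gamma$ along their first variable and
apply the same identity to the minors, we get
\begin{equation}\label{adj}
\gamma(x,y)=v(y)^*\adj M\bigl(u(x,\cdot)\overline{u(y,\cdot)}\bigr)\,v(x),
\end{equation}
where $\adj$ is the adjugate. For bosons on the line this is the formula of
Pezer and Buljan \cite{PB}.

We discard the points where $v$ vanishes. By \eqref{adj} the functions
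$\eta_x=\sqrt N\,\Psi(x,\cdot)/|v(x)|$ are unit vectors, and we put
$$
g(x,y)=\langle\eta_x,\eta_y\rangle=\frac{\gamma(x,y)}{|v(x)||v(y)|}.
$$
Thus $|g|\leq1$, and $\lambda(\Phi,u)$ is the norm of the kernel $g$ on
$L^2(\rho)$. The \emph{energy} of a bounded function $w$ is the quadratic
form
$$
\En(w)=\frac12\iint|K(y,y')|^2\,|w(y)-w(y')|^2\,dy\,dy'.
$$

\begin{lem}\label{energy}
We have $|g(x,y)|^2\leq\exp(1-\En(w))$, where
$w=u(x,\cdot)\overline{u(y,\cdot)}$.
\end{lem}

\begin{proof}
Let $\sigma_1\geq\dots\geq\sigma_N$ be the singular values of $M(w)$. As
$|w|=1$, we have $\En(w)=N-\tr M(w)^*M(w)=\sum(1-\sigma_i^2)$. Therefore
$$
|g(x,y)|^2\leq\|\adj M(w)\|^2=\prod_{i<N}\sigma_i^2
\leq\prod_{i<N}e^{\sigma_i^2-1}\leq e^{1-\En(w)}.
$$
\end{proof}

\begin{mthm}
Let $\Phi$ be any Slater determinant of $N\geq2$ orbitals.

\noindent
{\rm i)} There are absolute constants $C,c>0$ such that for every $d$ and
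every odd phase $u$,
$$
\lambda(\Phi,u)\leq CN\exp\bigl(-c\sqrt{\log N}\bigr).
$$

\noindent
{\rm ii)} Let $d=2$ and $u(x,y)=\chi((x-y)/|x-y|)$ for $x\neq y$, where
$\chi$ is a continuous odd map of the unit circle to itself. There are
$C,c>0$ depending only on $\chi$ such that
$$
\lambda(\Phi,u)\leq CN^{1-c}.
$$

\noindent
{\rm iii)} Let $d=1$ and $0<a<1$. There is $C$ depending only on $a$ such
that
$$
\lambda(\Phi,u_a)\leq CN^{2a(1-a)}(\log N)^{\frac12-a(1-a)}.
$$
\end{mthm}

\medskip
{\it Remark 1}: The power of $N$ in iii) is that of the ground state on a
circle \cite{CK,SC}, but we do not know whether the logarithm can be
removed. The rates in i) and ii) are probably not optimal. We know of no
example exceeding the order $N^{3/4}$ of Girvin and MacDonald, and our
proof does not reach that exponent.

\begin{cor}
The three bounds hold for all mixtures of Slater determinants with $N$
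particles. In particular they hold when $u$ is attached to a canonical
Gibbs state of noninteracting fermions in arbitrary external fields, and
they persist under any one-particle unitary evolution.
\end{cor}

\begin{proof}
The density matrix of a mixture is the corresponding average of density
matrices, and the operator norm is convex. A Gibbs state is a mixture of
Slater determinants of eigenfunctions, and a one-particle unitary map
preserves orthonormality of the orbitals.
\end{proof}

\begin{cor}\label{lattice}
Part {\rm i)} holds with $\R^d$ replaced by any countable set $\Gamma$ with
counting measure. Part {\rm iii)} holds with $\R$ replaced by
$\Gamma\subset\mathbb Z$.
\end{cor}

\begin{proof}
We may suppose $\Gamma\subset\mathbb Z$ in both cases. Extend the orbitals
to be constant on the intervals $[j,j+1)$, $j\in\Gamma$, and zero
elsewhere. Extend $u$ in the same way on pairs of distinct such intervals,
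and by $u_{1/2}$, respectively $u_a$, on all other pairs of points. Since
$\Phi$ vanishes when two particles lie in one interval, the new $\Psi$ is
the piecewise constant extension of the old one. Hence $\lambda$ is
unchanged.
\end{proof}

{\it Remark 2}: The ground state of hard-core bosons at half filling on the
square lattice is condensed \cite{KLS}. By Corollary \ref{lattice}, no
trial state formed from a Slater determinant by a Jordan--Wigner
transformation has this property, whatever strings or fluxes are chosen.

\section{Proof of the main theorem}

Parts i) and ii) are proved together. If $\lambda$ is large, Lemma
\ref{energy} supplies many functions of small energy. Oddness of $u$ lets
us combine them into potentials which are high on a small set and still
have small energy. Such potentials force $g$ to be small, by the following
version of the method of McBryan and Spencer \cite{MS} and Koma and Tasaki
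\cite{KT}. That small density fluctuations obstruct condensation is an idea
of Pitaevskii and Stringari \cite{PS}. For a bounded real function $H$ let
$$
\Co(H)=\iint|K(y,y')|^2\bigl(\cosh(H(y)-H(y'))-1\bigr)\,dy\,dy'.
$$

\begin{lem}\label{tilt}
Let $Q$ and $Y$ have mass at least one. Suppose that $H\geq L$ on $Q$, and
let $Y'=\{y\in Y;\ H(y)\leq L/2\}$. Then
$$
\iint_{Q\times Y'}|g|^2d\rho\,d\rho\leq
2\rho(Q)\rho(Y)\exp\bigl(-L/4+\Co(H)/2\bigr).
$$
\end{lem}

\begin{proof}
The left side equals $\iint_{Q\times Y'}|\gamma|^2dx\,dy$, and
Cauchy--Schwarz gives
$$
|\gamma(x,y)|^2\leq
N\!\int|\Phi(x,\mathbf z)|^2e^{\frac12\sum H(z_j)}d\mathbf z\cdot
N\!\int|\Phi(y,\mathbf z)|^2e^{-\frac12\sum H(z_j)}d\mathbf z.
$$
Write $\langle\,\cdot\,\rangle$ for the mean with respect to $|\Phi|^2$,
$N_Q$ for the number of particles in $Q$, and
$\widehat H=\sum_{j=1}^NH(x_j)$. After integration, a second use of
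Cauchy--Schwarz and \eqref{det} give the upper bound
$$
e^{-L/4}\langle N_Qe^{\widehat H/2}\rangle
\langle N_Ye^{-\widehat H/2}\rangle
\leq e^{-L/4}\bigl(\langle N_Q^2\rangle\langle N_Y^2\rangle
\det P\bigr)^{1/2},
$$
where $P=M(e^H)M(e^{-H})$. By \eqref{det}, $N_Q$ is distributed as a sum of
independent Bernoulli variables, so
$\langle N_Q^2\rangle\leq\rho(Q)^2+\rho(Q)\leq2\rho(Q)^2$. The same holds
for $Y$. Finally $P$ has positive eigenvalues, whence
$\log\det P\leq\tr P-N=\Co(H)$.
\end{proof}

The potentials will be martingales on a finite tree. We need a standard
estimate of John--Nirenberg type (see \cite{Ga}), which we prove in the
form used here. The symbol $\E_k$ is conditional expectation at time $k$.

\begin{lem}\label{mart}
Let $0=G_0,G_1,\dots,G_n$ be a real martingale such that
$|G_k-G_{k-1}|\leq\frac12$ and $\E_k(G_n-G_k)^2\leq\frac18$ for all $k$.
Then
$$
\E\cosh G_n\leq1+4\,\E G_n^2\leq2.
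$$
\end{lem}

\begin{proof}
Let $b_k=\E_{k-1}(G_k-G_{k-1})^2$ and $\Sigma=\sum b_k$, so that
$\E\Sigma=\E G_n^2$. From $e^t\leq1+t+t^2$ for $|t|\leq1$ we get
$\E e^{\pm2G_n-4\Sigma}\leq1$, and hence
$\E e^{\pm G_n}\leq(\E e^{4\Sigma})^{1/2}$. Next,
$\Sigma^p\leq p!\sum_{k_1\leq\dots\leq k_p}b_{k_1}\cdots b_{k_p}$ and
$\E_{k-1}\sum_{j\geq k}b_j\leq\frac18$. Summing successively over
$k_p,\dots,k_2$, we find $\E\Sigma^p\leq p!\,8^{1-p}\,\E\Sigma$. Thus
$\E e^{4\Sigma}\leq1+8\,\E\Sigma$, and the claim follows.
\end{proof}

Let $u$ be odd. Define $\delta\in(0,1]$ and $T>1$ by
$$
\iint|g|^2d\rho\,d\rho=\delta^2N^2,\qquad e^{1-T}=\delta^2/2.
$$
Comparison with the Hilbert--Schmidt norm gives
\begin{equation}\label{lambdaT}
\lambda(\Phi,u)\leq\delta N=\sqrt{2e}\,e^{-T/2}N,
\end{equation}
so our task is to bound $T$ from below. Choose $x_0$ with
$\int|g(x,x_0)|^2d\rho(x)\geq\delta^2N$, and put
$$
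S=\{x;\ |g(x,x_0)|^2\geq e^{1-T}\},\qquad
w_x=u(x,\cdot)\overline{u(x_0,\cdot)}.
$$
From $|g|\leq1$ and Lemma \ref{energy} we obtain
\begin{equation}\label{S}
\rho(S)\geq e^{1-T}N,\qquad \En(w_x)\leq T\quad(x\in S).
\end{equation}

\begin{lem}\label{tree}
Let $\ep$ be uniformly distributed on a finite set $E$, and let $L\geq0$.
Let $Q_\ep$ be disjoint subsets of $S$, all of the same mass, which is at
least one. Let $H_\ep$ be bounded real functions such that

{\rm (a)} with probability at least $\frac19$, $H_\ep\geq L$ on $Q_\ep$;

{\rm (b)} $\E\cosh H_\ep(y)\leq2$ for every $y$;

{\rm (c)} $\E\,\Co(H_\ep)\leq T$.

\noindent
Then $L\leq54T$.
\end{lem}

\begin{proof}
Let $E'$ consist of those $\ep$ for which $H_\ep\geq L$ on $Q_\ep$ and
$\Co(H_\ep)\leq18T$. By (a) and (c), $|E'|\geq|E|/18$. Put
$Y=\bigcup_{\ep\in E'}Q_\ep$, and let $\Pi$ be the $\rho$-average over
$x\in Y$ of the orthogonal projections onto $\eta_x$. As $Y\subset S$,
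$$
e^{2-2T}\leq\langle\Pi\eta_{x_0},\eta_{x_0}\rangle^2\leq\tr\Pi^2
=\frac1{\rho(Y)^2}\sum_{\ep\in E'}\iint_{Q_\ep\times Y}|g|^2d\rho\,d\rho.
$$
By Lemma \ref{tilt}, the points $(x,y)$ with $H_\ep(y)\leq L/2$ contribute
at most $2e^{-L/4+9T}$ to the right side. By (b), each $y$ satisfies
$H_\ep(y)>L/2$ for at most $4e^{-L/2}|E|\leq72e^{-L/2}|E'|$ indices $\ep$.
So the other points contribute at most $72e^{-L/2}$. Altogether
$e^{2-2T}\leq74e^{-L/4+9T}$, which gives $L\leq54T$.
\end{proof}

{\it Proof of} i): We claim that every $B\subset S$ of positive mass
contains sets $B_+$ and $B_-$ of mass $\rho(B)/64$ for which there is a
function $h$ with
\begin{equation}\label{cut}
-1\leq h\leq1,\qquad h=\pm1\ \text{on}\ B_\pm,\qquad \En(h)\leq9T.
\end{equation}
Let $\rho_B$ be the normalized restriction of $\rho$ to $B$. The kernel
$\tilde u(x,y)=w_x(y)\overline{u(x_0,x)}$ is an odd phase. Hence
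$m(x)=\int\tilde u(x,y)d\rho_B(y)$ has mean zero, and in $L^2(\rho_B)$
$$
2\|m\|^2=\iint\tilde u(x,y)\overline{(m(x)-m(y))}\,d\rho_B\,d\rho_B
\leq\sqrt2\,\|m\|.
$$
Thus $|m(x)|^2\leq\frac12$ for some $x\in B$, and for this $x$ the function
$w_x$ has variance at least $\frac12$. Its real part or its imaginary part
is then a function $f$ with variance at least $\frac14$, $|f|\leq1$ and
$\En(f)\leq T$. Let $p\leq q$ be quantiles of $f$ at the levels
$\frac1{64}$ and $\frac{63}{64}$, and let $f_0=f-(p+q)/2$. We have
$$
\frac14\leq\int f_0^2\,d\rho_B\leq\frac{(q-p)^2}4+\frac18,
$$
so $(q-p)/2>\frac13$. The truncation of $3f_0$ to $[-1,1]$ therefore
satisfies \eqref{cut} for suitable $B_\pm$.

Suppose $\rho(S)\geq64$, and let $n$ be the largest integer with
$64^n\leq\rho(S)$. Starting from $B_\emptyset=S$, apply the claim
repeatedly. To each word $\tau$ in the signs $\pm$ of length less than $n$
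it assigns sets $B_{\tau\pm}\subset B_\tau$ and a function $h_\tau$. For
$\ep\in\{\pm1\}^n$ put
$$
Q_\ep=B_\ep,\qquad
H_\ep=s\sum_{k=1}^n\ep_k\,h_{\ep_1\dots\ep_{k-1}},\qquad
s=\frac1{9\sqrt n}.
$$
Then $H_\ep=\sqrt n/9$ on $Q_\ep$. For fixed $y$ and $y'$, the partial sums
of $H_\ep(y)$ and of $H_\ep(y)-H_\ep(y')$ are martingales with increments
at most $2s$ in modulus. Since $4s^2n\leq\frac18$, Lemma \ref{mart} applies
to both. It gives (b) and
$$
\E\,\Co(H_\ep)\leq8\,\E\,\En(H_\ep)\leq8s^2n\cdot9T\leq T.
$$
By Lemma \ref{tree}, $\sqrt n\leq486T$. Whether or not $\rho(S)\geq64$, we
conclude from \eqref{S} that
$$
\log N\leq T+\log\rho(S)\leq T+\bigl((486T)^2+1\bigr)\log64.
$$
Together with \eqref{lambdaT} this proves i). \qed

\medskip
{\it Proof of} ii): Divide the circle into $101$ equal arcs. We find
$S'\subset S$ with $\rho(S')\geq\rho(S)/101$ on which $u(x_0,\cdot)$ is
within $\frac1{32}$ of a constant of modulus one. We claim that there is
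$\theta\in(0,1)$, depending only on $\chi$, such that every $B\subset S'$
of positive mass contains disjoint sets $B_0,B_1,B_2$ of mass
$\theta\rho(B)$ with the following property. For some $\omega$ of modulus
one,
\begin{equation}\label{three}
|w_x(y)-\omega\operatorname{sgn}(j-i)|\leq\tfrac1{16}
\qquad(x\in B_i,\ y\in B_j,\ i\neq j).
\end{equation}

Take $q$ lines through the origin which cut the plane into $2q$ sectors, on
each of which $\chi$ oscillates by at most $\frac1{32}$. By Ramsey's
theorem there is an $r$ such that every colouring of the pairs from
$\{1,\dots,r\}$ with $2q$ colours has a monochromatic triple. Split $B$
into $r$ numbered sets of equal mass.

Consider two of these sets and a linear form $\ell$ defining one of the
lines. As $\rho$ is absolutely continuous, a median of $\ell$ halves each
set. In the set with the smaller median keep the half below its median, and
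in the other keep the half above its median. Then $\ell(x-y)$ has constant
sign on the product of the two halves. Do this in turn for all pairs and
all lines. Each set now has mass $\theta\rho(B)$ with
$\theta=2^{-q(r-1)}/r$. For $i<j$, the differences $x-y$ with $x$ in the
$i$-th set and $y$ in the $j$-th lie in a single sector, which we take as
the colour of the pair. Since $u$ is odd, a monochromatic triple satisfies
\eqref{three}.

Suppose $\theta\rho(S')\geq1$, and let $n$ be the largest integer with
$\theta^n\rho(S')\geq1$. Iterating from $B_\emptyset=S'$, we obtain sets
$B_\tau$ and numbers $\omega_\tau$ indexed by words in $0,1,2$. Put
$Q_\ep=B_\ep$ for $\ep\in\{0,1,2\}^n$. Let $W_\tau$ be the $\rho$-average
of $w_x$ over the union of those $Q_\ep$ for which $\ep$ begins with
$\tau$. Then $|W_\tau|\leq1$, $W_\tau=\frac13\sum_iW_{\tau,i}$, and
$\En(W_\tau)\leq T$ by convexity. With indices read modulo $3$, define
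$$
h_{\tau,i}=\RE\bigl(\overline{\omega_\tau}\,
(W_{\tau,i-1}-W_{\tau,i+1})\bigr),\qquad
H_\ep=\frac1{10}\sum_{k=1}^nh_{\ep_1\dots\ep_{k-1},\,\ep_k}.
$$
This is a ternary martingale analogue of the Hilbert transform, of the kind
studied by Janson \cite{J}.

By \eqref{three}, on $Q_\ep$ the $k$-th term of the sum is at least
$2-\frac18$ if $\ep_k=1$, and at least $-\frac18$ otherwise. Markov's
inequality for the number of $k$ with $\ep_k\neq1$ shows that, with
probability at least $\frac19$, at least $n/4$ of the $\ep_k$ equal $1$.
Hence (a) holds with $L=3n/80$.

Fix $y$ and $y'$. Let $f_k$ be either $W_\tau(y)$ or
$W_\tau(y)-W_\tau(y')$, with $\tau=\ep_1\dots\ep_k$. It is a complex
martingale bounded by $2$. Let $G_k$ be the corresponding partial sum of
$H_\ep(y)$ or of $H_\ep(y)-H_\ep(y')$. Since $\sum_ih_{\tau,i}=0$, this is
a martingale, with increments at most $\frac25$ in modulus. For three
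complex numbers, the mean of the squared distances between them is three
times their variance. Consequently
$$
\E_k(G_n-G_k)^2\leq\tfrac3{100}\,\E_k|f_n-f_k|^2
\leq\tfrac3{100}\,\E_k|f_n|^2\leq\tfrac18.
$$
Lemma \ref{mart} now gives (b) and
$\E\,\Co(H_\ep)\leq\frac{24}{100}\,\E\,\En(W_\ep)\leq T$. By Lemma
\ref{tree}, $n\leq1440T$. In all cases, therefore,
$$
\log N\leq T+\log101+(1440T+1)\log(1/\theta),
$$
and ii) follows from \eqref{lambdaT}. \qed

\medskip
The exact exponent in iii) requires a finer tool than Lemma \ref{tilt}.
From now on $C$ denotes constants depending only on $a$. We put
$\xi=e^{\pi ia}$ and
$$
\beta=a^2+(1-a)^2=1-2a(1-a).
$$
Let $r$ and $r'$ be independent real random variables with density
$\sin(\pi a)/(\pi|r-\xi|^2)$, the Poisson kernel of the upper half plane at
$\xi$. If a nonzero rational function $f$ has no pole in the open upper
half plane, then
\begin{equation}\label{poisson}
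\log|f(\xi)|\leq\E\log|f(r)|,
\end{equation}
with equality if it has no zero there either. This is checked on linear
factors. The variable $r$ is positive with probability $1-a$, and $1/r$ has
the same law as $r$. Hence $rr'$ is positive with probability $\beta$. Its
law conditioned on being positive, which we call $\kappa$, is invariant
under $t\mapsto1/t$.

\begin{lem}\label{reflect}
Let $A$ be a hermitian matrix with $0\leq A\leq1$, let $e$ and $e'$ be unit
vectors, and let $R(z)=e'^*(1+(z-1)A)^{-1}e$. Then
$$
\bigl|e'^*\adj(1+(\xi^2-1)A)\,e\bigr|^2\leq
C\Bigl(\int_0^\infty t\,|R(t)|^2d\kappa(t)\Bigr)^\beta.
$$
\end{lem}

\begin{proof}
We may assume $R\neq0$. The polynomial $D(z)=\det(1+(z-1)A)$ is real, its
zeros lie in $(-\infty,0]$, and $D(1)=1$. The function
$$
f(z)=R(\xi z)D(\xi z)/D(\bar\xi z)
$$
has a polynomial numerator, so it has no pole in the open upper half plane.
Its value at $\xi$ is the quantity to be estimated, and
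$|f(r)|=|R(r\xi)|$ for real $r\neq0$. We apply \eqref{poisson} to $f$ and
then to $z\mapsto R(rz)$, whose poles are real. The result is
\begin{equation}\label{two}
\log|f(\xi)|\leq\E\log|R(rr')|.
\end{equation}

We next show that $\E\log^+|R(rr')|\leq C$. Diagonalizing $A$, write
$R=R_1-R_2+iR_3-iR_4$, where each $R_k$ has the form
$\sum_jc_j/(1-\alpha_j+\alpha_jz)$ with $0\leq\alpha_j\leq1$, $c_j\geq0$
and $\sum c_j\leq1$. Let $\sigma$ be the sign of $r$. On the upper half
plane $\sigma\operatorname{Im}R_k(rz)\leq0$, so $R_k(rz)-i\sigma$ has
neither zeros nor poles there. By the equality case of \eqref{poisson}, the
mean of $\log|R_k(rr')-i\sigma|$ over $r'$ is
$$
\log|R_k(r\xi)-i\sigma|\leq
\log\Bigl(1+\frac{1+|r|^{-1}}{\sin\pi a}\Bigr).
$$
Here we used that the line through $1$ and $z$ has distance
$|\operatorname{Im}z|/|1-z|$ from the origin. The right side is integrable
in $r$. On the real axis $\max(1,|R|)\leq4\prod_k|R_k-i\sigma|$, and the
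assertion follows.

The event $rr'<0$ thus contributes at most $C$ to \eqref{two}. As
$\int\log t\,d\kappa=0$, the event $rr'>0$ contributes
$\frac\beta2\int\log(t|R(t)|^2)d\kappa$. Jensen's inequality finishes the
proof.
\end{proof}

{\it Proof of} iii): For $x\leq y$ put $A=A(x,y)=\int_x^yv(z)v(z)^*dz$ and
$V(x,y)=\tr A(1-A)$. For $t>0$ let
$$
R_t(x,y)=\frac{v(y)^*(1+(t-1)A)^{-1}v(x)}{|v(x)||v(y)|},\qquad
\nu(x,y)=\int t\,|R_t(x,y)|^2d\kappa(t).
$$
The function $u_a(x,\cdot)\overline{u_a(y,\cdot)}$ equals $\xi^2$ on
$[x,y)$ and $1$ elsewhere, so its energy is $4\sin^2(\pi a)V(x,y)$. By
\eqref{adj} and Lemmas \ref{reflect} and \ref{energy},
\begin{equation}\label{pointwise}
|g|^2\leq C\nu^\beta,\qquad |g|^2\leq\exp\bigl(1-4\sin^2(\pi a)V\bigr).
\end{equation}

The measure $d\mu=\nu\,d\rho\,d\rho$ on $\{x<y\}$ can be integrated
exactly. The matrix $A$ is absolutely continuous in each endpoint, and
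differentiating first in $y$ and then in $x$ gives
$$
\partial_x\partial_y\log\det(1+(t-1)A)
=c_t\cdot t\,|R_t(x,y)|^2|v(x)|^2|v(y)|^2,
$$
where $c_t=(t-1)^2/t=c_{1/t}$. Add the same identity for $1/t$, and note
that $(1+(t-1)A)(1+(t^{-1}-1)A)=1+c_tA(1-A)$. If we set
$$
U(x,y)=\int\frac{\log\det(1+c_tA(1-A))}{2c_t}\,d\kappa(t),
$$
it follows that for
$-\infty\leq x_1\leq x_2\leq y_1\leq y_2\leq\infty$
$$
\mu([x_1,x_2]\times[y_1,y_2])
=U(x_1,y_1)+U(x_2,y_2)-U(x_1,y_2)-U(x_2,y_1).
$$
We have $0\leq U\leq V/2$. Moreover $U(-\infty,x)=U(x,\infty)$, because
$A(-\infty,x)=1-A(x,\infty)$. Adding the formulas for two rectangles, we
obtain
\begin{equation}\label{cross}
\mu((-\infty,x]\times[x,y])+\mu([x,y]\times[y,\infty))
=2U(x,y)\leq V(x,y).
\end{equation}

Now put $T=\log N/(2\sin^2\pi a)$ and $\Omega=\{x<y;\ V(x,y)\leq T\}$. Let
$I$ and $J$ be adjacent intervals, $I$ to the left of $J$, each of mass
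$l$. We claim that, as an operator on $L^2(\rho)$,
\begin{equation}\label{box}
\|g\,1_{\Omega\cap(I\times J)}\|\leq CT^{\beta/2}l^{1-\beta}.
\end{equation}
Consider the continuous monotone functions
$$
p(x)=\mu\bigl((I\cap(x,\infty))\times J\bigr),\qquad
q(y)=\mu\bigl(I\times(J\cap(-\infty,y))\bigr)
$$
on $I$ and $J$. The symmetric difference of these two rectangles lies in
the union of the rectangles in \eqref{cross}, so
$|p(x)-q(y)|\leq V(x,y)$. Let $I_m=\{mT\leq p<(m+1)T\}$ and
$J_m=\{mT\leq q<(m+1)T\}$. Then $\Omega\cap(I\times J)$ is covered by the
blocks $I_m\times J_{m'}$ with $|m-m'|\leq1$, and $\mu(I_m\times J)\leq T$.
By \eqref{pointwise} and H\"older's inequality,
$$
\iint_{I_m\times J_{m'}}|g|^2d\rho\,d\rho\leq CT^\beta l^{2-2\beta}.
$$
For each of the three values of $m-m'$, the blocks have disjoint rows and
disjoint columns. The norm of their sum is then at most the largest of
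their Hilbert--Schmidt norms, which proves \eqref{box}.

Finally, bisect $\R$ repeatedly into intervals of equal mass, until the
mass is at most one. A pair $x<y$ either lies in one final interval, or
lies in $I\times J$ for the two halves $I,J$ of exactly one bisected
interval. The pairs of $\Omega$ of the first kind contribute at most $1$ to
the norm, since $|g|\leq1$. The rectangles $I\times J$ created at the
$j$-th step have $l=2^{-j}N$, and they too have disjoint rows and columns.
The pairs $x<y$ outside $\Omega$ satisfy $|g|\leq\sqrt e/N$ by
\eqref{pointwise}, so they contribute at most $\sqrt e$. The part of $g$ on
$x>y$ is the adjoint of the part on $x<y$. Since $\beta<1$, we arrive at
$$
\lambda(\Phi,u_a)\leq
2\Bigl(1+\sqrt e+CT^{\beta/2}\sum_{j\geq1}(2^{-j}N)^{1-\beta}\Bigr)
\leq CN^{1-\beta}(\log N)^{\beta/2},
$$
which is the assertion of iii). \qed

\end{document}
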